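\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sd}{\mathsf{d}}
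\newcommand{\co}{\mathsf{c}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\sloppy
\title{Sheaf cohomology of Hamiltonian loop group spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic line bundles on the infinite dimensional complex manifolds underlying Hamiltonian loop group spaces. For real-analytic loops we prove the Borel-Weil-Bott theorem in all degrees. We deduce that on a Hamiltonian loop group space with a compact K\"ahler cross-section, the Euler characteristic of the prequantum line bundle exists and equals the index-theoretic quantization. For smooth loops, and for Sobolev loops, both statements are false: on every affine coadjoint orbit and every moduli space of framed bundles, a line bundle with a non-zero section has infinite dimensional first cohomology. Moreover, the smooth based loop group carries uncountably many topologically trivial holomorphic line bundles.
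\end{abstract}
\maketitle

\section{Introduction}
Let $H$ be a compact, simple, simply connected Lie group, and let $\M$ be a proper Hamiltonian $LH$-space with a prequantum line bundle $L$ at level $k>0$. Loizides and Song \cite{LS} attach to this data a virtual positive energy representation $Q(\M,L)$, using a Dirac operator on a finite dimensional submanifold of $\M$. Their definition agrees with the earlier one of Meinrenken in twisted K-homology \cite{Mein,Loi}. Both are substitutes for an index on $\M$ itself which, as is pointed out in \cite{LS}, has no evident meaning.

The basic examples, affine coadjoint orbits and moduli spaces of flat connections, are complex manifolds. For a compact complex manifold the index in question is the Euler characteristic
\begin{equation}\label{eqn:Euler}
\sum_q(-1)^q\,\rH^q(\M,L)
\end{equation}
of the sheaf of holomorphic sections. The groups in \eqref{eqn:Euler} are defined in any dimension, and require neither a measure nor an adjoint. So it makes sense to ask whether \eqref{eqn:Euler} is $Q(\M,L)$. For coadjoint orbits, this is the question of whether Bott's theorem holds for loop groups.

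In degree $0$ the answer for orbits is the Borel-Weil theorem of Pressley and Segal \cite[Chapter 11]{PS}, see also \cite{Neeb}. Higher cohomology is understood for the algebraic models of these spaces, by work of Kumar and Mathieu for flag varieties \cite{Kumar,Mathieu} and of Teleman for moduli of bundles \cite{TelBWB}. To our knowledge it had not been determined for the manifolds themselves. In this paper we show that the answer depends on the regularity of the loops, and that it changes between smooth and real-analytic.

For \emph{real-analytic} loops we prove the full Borel-Weil-Bott theorem (Theorem \ref{thm:BWB}). If $\lambda$ is a dominant weight, $V_\lambda$ the corresponding positive energy representation and $w$ an element of the affine Weyl group, then
\begin{equation}\label{eqn:IntroBWB}
\rH^q(L^\omega H/T,L_{w\cdot\lambda})=\begin{cases}\V_\lambda&q=l(w),\\0&q\ne l(w),\end{cases}
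\end{equation}
where $\V_\lambda$ is the space of linear forms on $V_\lambda$ that grow subexponentially in the energy. All other homogeneous line bundles are acyclic. These are the actual sheaf cohomology groups; we do not pass to a Hausdorff quotient or to finite energy vectors. For any $\M$ with a compact K\"ahler cross-section we deduce that quantization commutes with reduction in each degree,
\[ \rH^q(\M^\omega,L)\simeq\bigoplus_\lambda\rH^q(\M_\lambda,L^{\mathrm{red}}_\lambda)\otimes\V_\lambda, \]
and that \eqref{eqn:Euler} equals $Q(\M,L)$, up to the duality usual in Borel-Weil theory (Theorem \ref{thm:RR}).

For \emph{smooth} loops, as in \cite{PS}, and for \emph{Sobolev} loops, as in \cite{LS}, we prove that \eqref{eqn:IntroBWB} fails and that \eqref{eqn:Euler} has no such meaning (Theorem \ref{thm:Smooth}). If $\M$ is a coadjoint orbit, or a moduli space of framed bundles in any genus, then every holomorphic line bundle $L$ satisfies
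\[ \rH^0(\M,L)\ne0\quad\Rightarrow\quad\dim\rH^1(\M,L)=\infty. \]
This includes the trivial bundle, and the holomorphic Picard group of $\M$ contains a vector space of uncountable dimension. In particular the Picard group of the smooth based loop group $\Omega H$ is not $\bZ$, although that of the algebraic affine Grassmannian is \cite{Kumar}. The closest earlier result we know is due to Lempert and Zhang \cite{LZ}, who found that $\rH^{0,1}$ of the free loop space of $\bP^1$ is infinite dimensional and sensitive to regularity. Their complex structure is the point-wise one, and their classes are given by local functionals; ours have a different origin.

As motivation for the proofs, consider $\rH^1$ of the trivial bundle on $LH/T$. The big cell is a group $\N$ of holomorphic maps on the disc, and its polynomial Lie algebra has finitely many generators $f_i$. The group $\rH^1$ is the obstruction to concluding that a formal power series on $\N$ converges when its derivatives along the $f_i$ do. One therefore has to express a derivative of frequency $E$ through the $f_i$, and estimate the cost. We show that the cost is at most $e^{o(E)}$, which real-analytic loops can absorb, but exceeds every power of $E$, which smooth loops cannot. The upper bound, which is needed in all degrees and with coefficients in $V_\lambda$, is proved in Section \ref{sec:Vanishing}. It rests on the fact that a vector in a unitary representation cannot hold all of its energy in the low modes. The lower bound, in Section \ref{sec:Smooth}, uses a factorization of loops into dyadic blocks of frequencies.

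We do not settle the real-analytic case for moduli spaces of positive genus or with several marked points; see Section \ref{sec:Remarks}. Section \ref{sec:Prelim} collects background material. A short appendix contains the two facts from infinite dimensional complex analysis that we need.

\vspace{0.3cm}
\noindent\textbf{Notation.}
The complexification $G$ of $H$ is regarded as a subgroup of a special linear group. We fix a maximal torus $T\subset H$, a Borel subgroup $B_+\supset T$, and the opposite unipotent subgroup $N_-$. The Lie algebra $\g$ carries the basic inner product $(\cdot,\cdot)$, the involution $x\mapsto x^\ast$ defined by $H$, and the resulting Hermitian norm. The dual Coxeter number is $\mathrm h^\vee$.

A map between open subsets of locally convex spaces is holomorphic if it is continuous and holomorphic on complex lines. The cohomology of a holomorphic bundle always means that of its sheaf of holomorphic sections. The letters $c,C$ denote positive constants which may change from line to line.

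\section{Loop groups and flag manifolds}\label{sec:Prelim}
In this section we fix conventions and state the known results that will be used. General references are \cite{PS,Kumar}.

\subsection{Three classes of loops.}
Let $L^rG$ be the group of loops of Sobolev class $r$ if $\frac12<r<\infty$, of smooth loops if $r=\infty$, and of real-analytic loops if $r=\omega$. The last has the inductive limit topology defined by bounded holomorphic maps on annuli around $|z|=1$. Let $\N^r$ consist of the loops extending holomorphically to $|z|<1$ with $\gamma(0)\in N_-$, and let $\N^r_m$, $m\ge1$, be the subgroup where $\gamma=1+O(z^m)$. Let $\B^r$ consist of the loops extending holomorphically to $1<|z|\le\infty$ with $\gamma(\infty)\in B_+$. Put
\[ \n=\n_-\oplus z\g[z],\qquad\n_m=z^m\g[z],\qquad\cU=U(\n). \]
We grade $\n$ by the degree in $z$ and give it the $L^2$ inner product. It acts on functions by $\sR_\xi F(\gamma)=\frac{d}{dt}\big|_0F(\gamma e^{t\xi})$.

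Let $\bA$ be the space of germs of holomorphic functions on the closed unit disc. By Taylor expansion it is the space of exponentially decreasing sequences, so $\bA\simeq\bA\times\bC\simeq\bA\times\bA$. The map $\gamma\mapsto(\log\gamma(0),\gamma^{-1}\gamma')$ is a biholomorphism $\N^\omega\simeq\bA$. The same map shows $\N^\omega_m\simeq\bA$. Hence the pre-image in $\N^\omega$ of an algebraic subgroup of the unipotent group $\N^\omega/\N^\omega_m$ is also biholomorphic to $\bA$.

\subsection{Positive energy representations.}
Let $\wh{LG}$ be the basic central extension. A \emph{weight} is a character of $T\times U(1)$, and $w\cdot\mu$ denotes the $\rho$-shifted action of the affine Weyl group. Fix a dominant weight $\lambda$ of level $k\ge0$, and put $\kappa=k+\mathrm h^\vee$. The irreducible highest weight module $V=V_\lambda=\bigoplus_{E\ge0}V(E)$ is unitary and graded by energy. The operator $x_m=xz^{-m}$ lowers the energy by $m$, has adjoint $(x^\ast)_{-m}$, and
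\[ [x_m,y_n]=[x,y]_{m+n}+km\delta_{m,-n}(x,y). \]
For an orthonormal basis $J^a$ of $\g$ set $A_m=\sum_a(J^a_m)^\ast J^a_m$. Let $c_\lambda$ be the value of $A_0$ on $V(0)$. The Sugawara formula reads
\begin{equation}\label{eqn:Sugawara}
\tfrac12A_0+\sum_{m>0}A_m=\kappa E+\tfrac12c_\lambda\qquad\text{on }V(E),
\end{equation}
and implies
\begin{equation}\label{eqn:EnergyBound}
\|x_mv\|\le C|x|\sqrt{E+|m|+1}\,\|v\|,\qquad v\in V(E).
\end{equation}

Let $V^\omega$ be the space of series $v=\sum v_E$ such that $\|v\|_R=\sum\|v_E\|R^E$ is finite for some $R>1$. Its dual is
\[ \V_\lambda=\big\{\ell\in V^\ast:\|\ell|_{V(E)}\|=O(R^E)\text{ for every }R>1\big\}. \]
The formal action of $\N^\omega$ on $\prod V(E)$ restricts to a holomorphic action on $V^\omega$ (cf. \cite{GW}). Indeed, if $\xi\in\Lie\N^\omega$ is holomorphic near $|z|\le R$, then \eqref{eqn:EnergyBound} gives $\|\xi v\|_{R''}\le C(R'-R'')^{-1/2}\|v\|_{R'}$ for $1<R''<R'\le R$. Dividing $[R'',R']$ into $n$ equal steps gives $\|\xi^nv\|_{R''}\le C^nn^{n/2}\|v\|_{R'}$, so the exponential series converges, uniformly for $\xi,v$ in compact sets.

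We need two facts from Lie algebra homology. Let $\partial_m$ be the Chevalley-Eilenberg boundary on $\wedge\n_m\otimes V$, and let $\Box_m=\partial_m\partial_m^\ast+\partial_m^\ast\partial_m$. The first fact is the affine version of Kostant's Laplacian formula (\cite[Section 3.4]{Kumar}, see also \cite{GL}): in total energy $E$,
\begin{equation}\label{eqn:Laplacian}
\Box_1=\kappa E+\tfrac12c_\lambda-\tfrac12\mathrm{Cas},
\end{equation}
where $\mathrm{Cas}\ge0$ is the Casimir operator of the diagonal action of $\g$.

The second is the BGG resolution. For a simple reflection $s$ let $\alpha_s^\vee$ be the coroot and $f_s\in\n$ the Chevalley generator. Given a reduced expression $w=s_1\cdots s_l$ put
\begin{equation}\label{eqn:Singular}
u_w=f_{s_1}^{m_1+1}\cdots f_{s_l}^{m_l+1},\qquad m_j=\pair{s_{j+1}\cdots s_l\cdot\lambda}{\alpha^\vee_{s_j}}\ge0.
\end{equation}
Then $\cU u_w\subset\cU u_v$ when $v\le w$. The modules $P_p=\bigoplus_{l(w)=p}\cU u_w$ form a free resolution of $V$ over $\cU$ \cite{RW}, \cite[Chapter 9]{Kumar}. The differential is the sum of these inclusions, with any choice of signs for which its square is zero.

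\subsection{The Birkhoff decomposition.}\label{sec:Birkhoff}
Until the end of Section \ref{sec:Application} all loops are real-analytic, and we write $\N,\B$ for $\N^\omega,\B^\omega$. The flag manifold is $X=L^\omega G/\B=L^\omega H/T$. A weight $\mu$ defines a line bundle $L_\mu$, whose sections are functions on $\wh{L^\omega G}$ with $F(gb)=\mu(b)F(g)$ for $b\in\wh{\B}$. Put $Y_w=\N w\B/\B$ and $U_w=w\N\B/\B$. We use the following consequences of the Birkhoff factorization \cite[Chapter 8]{PS}. (They hold for real-analytic loops, because the factors of a loop that is holomorphic on an annulus extend to that annulus.)
\begin{enumerate}
\item[(B1)] $X$ is the disjoint union of the $Y_w$. The set $U_w$ is open, is contained in $\bigcup_{v\le w}Y_v$, and trivializes each $L_\mu$.
\item[(B2)] $U_w\simeq\bA\times\bC^{l(w)}$, with $Y_w\simeq\N\cap w\N w^{-1}$ corresponding to $\bA\times0$.
\item[(B3)] If $ws>w$ then $U_w\cup U_{ws}\simeq\bA\times\bC^{l(w)}\times\bP^1$. The last factor is the fibre of the projection $X\to L^\omega G/\cP_s$, where $\cP_s$ is the minimal parahoric subgroup for $s$. In an affine coordinate $t$ on $\bP^1$ we have $U_w=\{t\ne\infty\}$, $U_{ws}=\{t\ne0\}$, $Y_w=\bA\times0\times\bC$, $Y_{ws}=\bA\times0\times\infty$ and $\sR_{f_s}=\partial/\partial t$. The bundle $L_\mu$ is pulled back from $\cO_{\bP^1}(\pair{\mu}{\alpha_s^\vee})$.
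\end{enumerate}

\section{A vanishing property for Lie algebra cohomology.}\label{sec:Vanishing}
The holomorphic functions $\cO(\N)$ form a $\cU$-module via $\sR$. The main result of this section concerns the purely algebraic Ext groups with these coefficients.

\begin{theorem}\label{thm:Ext}
For $q>0$ we have $\Ext^q_{\cU}(V_\lambda,\cO(\N))=0$. The map sending $\ell\in\V_\lambda$ to the homomorphism $v\mapsto(\gamma\mapsto\ell(\gamma v))$ is an isomorphism $\V_\lambda\simeq\Hom_{\cU}(V_\lambda,\cO(\N))$.
\end{theorem}

We will replace an arbitrary cocycle by one of subexponential growth, to which the Poincar\'e lemma applies. This strategy is familiar from the comparison of ordinary and polynomially bounded cohomology of groups, cf. \cite{Meyer}. Fix $q\ge0$. In this section constants depend on $\g$, $\lambda$ and $q$, but not on the energy $E$ or on the cut-off $M$.

\subsection{The energy in the high modes.}
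For an integer $M\ge1$ put $A=\sum_{m\ge M}A_m$.

\begin{lemma}\label{lem:HighModes}
If $E$ is sufficiently large, $M\le2E^{1/7}$ and $E'\le E$, then
\[ \kappa(E-E')+A\ge cE/M^2\qquad\text{on }V(E'). \]
\end{lemma}
\begin{proof}
Let $v\in V(E')$ be a unit vector. We may assume $E'\ge E/2$, hence $k>0$, and $\pair{Av}{v}\le\kappa E/4$. By \eqref{eqn:Sugawara} there is $0\le j<M$ with $\pair{A_jv}{v}\ge cE/M$. Finitely many $H$-conjugates of the coroot of a long root span $\g$. One of them, $h$, therefore satisfies $\|h_jv\|^2\ge cE/M$. Put $Z=h_j+h_{-j}$, a symmetric operator. For $j>0$ the vectors $h_{\pm j}v$ are orthogonal, so in all cases
\begin{equation}\label{eqn:Zv}
\|Zv\|^2\ge cE/M.
\end{equation}

Complete $h$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f=e^\ast$ and $e,f$ orthonormal. We claim that for $m\ge1$, as Hermitian forms on $V$,
\begin{equation}\label{eqn:FormIneq}
\pm Z\le A_m+A_{m+j}+k(2m+j).
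\end{equation}
Any operator $Y$ satisfies $-[Y,Y^\ast]\le Y^\ast Y$. For $j=0$ apply this to $e_m$ and $f_m$. For $j>0$ apply it to $Y_1=e_m\mp e_{m+j}$ and $Y_2=f_m\pm f_{m+j}$, and use
\[ [Y_1,Y_1^\ast]+[Y_2,Y_2^\ast]=2k(2m+j)\mp2Z,\qquad Y_1^\ast Y_1+Y_2^\ast Y_2\le2(A_m+A_{m+j}). \]

Let $n\ge M$ be an integer. Summing \eqref{eqn:FormIneq} over $M\le m<M+n$ gives $\pm nZ\le2A+5kn^2$. Put $v'=Zv/\|Zv\|$, evaluate these two inequalities on $v\pm v'$, and add:
\begin{equation}\label{eqn:Polarized}
n\|Zv\|\le\pair{Av}{v}+\pair{Av'}{v'}+5kn^2.
\end{equation}
For $m\ge M$ write $J^a_mZv=ZJ^a_mv+[J^a_m,Z]v$. The commutator involves only the positive modes $m\pm j$. Hence \eqref{eqn:Sugawara} and \eqref{eqn:EnergyBound} give $\pair{AZv}{Zv}\le CE(\pair{Av}{v}+1)$, and by \eqref{eqn:Zv}
\[ \pair{Av'}{v'}\le CM(\pair{Av}{v}+1). \]
Now take $n=\lfloor\|Zv\|/10k\rfloor$, which is at least $M$ for large $E$. Then $n\|Zv\|-5kn^2\ge cE/M$, so \eqref{eqn:Polarized} yields $\pair{Av}{v}+1\ge cE/M^2$. The lemma follows since $E/M^2\to\infty$.
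\end{proof}

\begin{lemma}\label{lem:Gap}
If $E$ is sufficiently large, $M\le2E^{1/7}$ and $p\le q$, then $\Box_M\ge1$ on the part of $\wedge^p\n_M\otimes V$ of energy $E$.
\end{lemma}
\begin{proof}
Let $x$ be a unit vector in this space, viewed as a chain for $\n_1$. Then $\partial_1x=\partial_Mx$ and $\partial_1^\ast x=\partial_M^\ast x+y_1+y_2$. Here $y_1+y_2$ is the part containing a factor of degree less than $M$, and is orthogonal to $\partial_M^\ast x$. The term
\[ y_1=-\sum_{0<m<M}\sum_aJ^a_{-m}\wedge\big(1\otimes(J^a_{-m})^\ast\big)x \]
comes from the action on $V$. As $x$ has no such factors, $\|y_1\|^2=\sum_{0<m<M}\pair{A_mx}{x}\le CE$. The term $y_2$ comes from the adjoint of the bracket. It is a sum of $O(M)$ terms of bounded norm, one for each basis vector of degree less than $M$, so $\|y_2\|\le CM$. The action of $\g$ on $\wedge^p\n_M$ is bounded, so $\pair{\mathrm{Cas}\,x}{x}\le\pair{A_0x}{x}+C\sqrt E$. Let $E'$ denote the energy operator of the factor $V$. By \eqref{eqn:Laplacian}, \eqref{eqn:Sugawara} and Lemma \ref{lem:HighModes},
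\begin{align*}
\pair{\Box_Mx}{x}&=\pair{\Box_1x}{x}-\|y_1+y_2\|^2\\
&\ge\pair{(\kappa(E-E')+A)x}{x}-CM\sqrt E\ \ge\ cE^{5/7}-CE^{9/14},
\end{align*}
which exceeds $1$ for large $E$.
\end{proof}

\subsection{A contracting homotopy.}
Let $C_p(E)$ be the part of $C_p=\wedge^p\n\otimes V$ of energy $E$, and let $\partial$ be the boundary operator. For $b\ge1$, the \emph{$b$-filtration} of $C_p$ is the increasing filtration whose $j^{th}$ term is spanned by the monomials with at most $j$ exterior factors of degree less than $b$.

\begin{proposition}\label{prop:Homotopy}
There is $E_0\ge2$, and for $E\ge E_0$, $p\le q$ there are maps $\eta\colon C_p(E)\to C_{p+1}(E)$, such that
\[ \partial\eta+\eta\partial=1,\qquad\|\eta\|\le E^C, \]
and $\eta$ preserves the $b$-filtration for every $1\le b\le E^{1/7}$.
\end{proposition}
\begin{proof}
Take $M=\lceil E^{1/7}\rceil$, and let $\n'$ be the span of the elements of $\n$ of degree less than $M$. Then $\wedge\n\otimes V=\wedge\n'\otimes(\wedge\n_M\otimes V)$. With the Koszul sign rule, $\partial=1\otimes\partial_M+\partial'$, where $\partial'$ strictly lowers the number of factors from $\n'$. By \eqref{eqn:EnergyBound}, $\|\partial'\|\le CM\sqrt E$ in degrees at most $q+1$.

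On $C_p(E)$ the second tensor factor has energy at least $E-qM$, so Lemma \ref{lem:Gap} applies to it. Thus $\eta'=1\otimes\partial_M^\ast\Box_M^{-1}$ is defined, has norm at most $1$, and
\[ \partial\eta'+\eta'\partial=1+\nu,\qquad\nu=\partial'\eta'+\eta'\partial'. \]
The operator $\nu$ commutes with $\partial$, and $\nu^{q+1}=0$. Put $\eta=\eta'(1+\nu)^{-1}$. For $b\le M$ both $\eta'$ and $\partial'$ preserve the $b$-filtration, the latter because a bracket has degree at least that of either argument.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Ext}.}
The standard free resolution of $V$ is $\cU\otimes C_\bullet$, with differential
\[ \sd(u\otimes x)=u\otimes\partial x+\sum_\xi u\xi\otimes\iota_\xi x. \]
Here $\xi$ runs over a homogeneous orthonormal basis of $\n$, and $\iota_\xi$ is contraction with the dual basis vector. A $q$-cochain is a linear map $\phi\colon C_q\to\cO(\N)$, extended $\cU$-linearly.

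\begin{definition}
A cochain $\phi$ is \emph{tempered} if for each compact $K\subset\N$ and $R>1$ there is a constant $C_{K,R}$ such that $\sup_K|\phi(x)|\le C_{K,R}R^E\|x\|$ for all $E$ and all $x\in C_q(E)$.
\end{definition}

\begin{lemma}\label{lem:Tempered}
Every $q$-cocycle is cohomologous to a tempered cocycle.
\end{lemma}
\begin{proof}
Extend $\eta$ by zero in energies below $E_0$, and then $\cU$-linearly. In degrees at most $q$ put $\tau=1-\sd\eta-\eta\sd$; this commutes with $\sd$. Let $x\in C_p(E)$. If $E<E_0$ then $\tau$ fixes $1\otimes x$. Otherwise
\[ \tau(1\otimes x)=\sum_\xi\xi\otimes\tau_\xi x,\qquad\tau_\xi=-(\iota_\xi\eta+\eta\iota_\xi)\colon C_p(E)\to C_p(E-\deg\xi), \]
and $\|\tau_\xi\|\le E^C$. Iterating $\tau$ produces terms
\begin{equation}\label{eqn:Words}
\xi_1\cdots\xi_j\otimes\tau_{\xi_j}\cdots\tau_{\xi_1}x,
\end{equation}
and a term stops changing once its second factor has energy below $E_0$.

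We bound the length $j$ of a non-zero term. Let $b=E^{1/14}$. Consider the initial steps, after which the energy is still at least $\sqrt E$. By Proposition \ref{prop:Homotopy}, each of them preserves the $b$-filtration, and strictly lowers it if $\deg\xi_i<b$. There are therefore at most $q+E/b$ such steps. Among the later steps at most $1+\sqrt E$ have positive degree. At most $q$ have degree zero, by the same argument applied to the $1$-filtration. Thus
\begin{equation}\label{eqn:Length}
j\le CE^{13/14}.
\end{equation}
In particular $\tau^n(1\otimes x)$ is eventually constant and killed by $\eta$. So $\pi=\lim\tau^n$ and $\eta_\infty=\sum_{n\ge0}\eta\tau^n$ are defined, and $1-\pi=\sd\eta_\infty+\eta_\infty\sd$. Hence a cocycle $\phi$ is cohomologous to $\phi\pi$.

By \eqref{eqn:Words} and \eqref{eqn:Length}, $\phi\pi(x)$ is a sum of $e^{o(E)}$ terms $\sR_{\xi_1}\cdots\sR_{\xi_j}\phi(x')$. In each of them $\sum\deg\xi_i\le E$, the vector $x'$ lies in the finite dimensional space $\bigoplus_{E'<E_0}C_q(E')$, and $\|x'\|\le e^{o(E)}\|x\|$. For $F\in\cO(\N)$,
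\[ \sR_{\xi_1}\cdots\sR_{\xi_j}F(\gamma)=\partial_{t_1}\cdots\partial_{t_j}\big|_0F(\gamma e^{t_1\xi_1}\cdots e^{t_j\xi_j}). \]
When $|t_i|\le R^{-\deg\xi_i}/j$, the product of exponentials is bounded on $|z|<R$ by a constant independent of $j$ and the $\xi_i$. It therefore stays in a fixed compact subset $K_R$ of $\N$. The Cauchy inequality gives
\[ \sup_K|\sR_{\xi_1}\cdots\sR_{\xi_j}F|\le j^jR^E\sup_{K\cdot K_R}|F|. \]
Since $j^j=e^{o(E)}$ and $R>1$ is arbitrary, $\phi\pi$ is tempered.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem} \ref{thm:Ext}.]
Let $\phi$ be a tempered $q$-cocycle. For $\xi_i\in\Lie\N$ and $v\in V^\omega$, the homogeneous components of $\xi_1\wedge\cdots\wedge\xi_q\otimes v$ decrease exponentially, uniformly on compact sets. So $\phi$ extends holomorphically to these arguments. For $v\in V^\omega$ define a holomorphic $q$-form on $\N$ by
\[ \alpha_v(\gamma)(\gamma\xi_1,\dots,\gamma\xi_q)=\phi(\xi_1\wedge\cdots\wedge\xi_q\otimes\gamma^{-1}v)(\gamma). \]
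By Cartan's formula, this correspondence takes the coboundary operator to the de Rham differential. Thus $d\alpha_v=0$.

If $q=0$ then $\alpha_v$ is the constant $\ell(v)=\phi(v)(1)$. So $\ell\in\V_\lambda$ and $\phi(v)(\gamma)=\ell(\gamma v)$. Conversely this formula defines a homomorphism for every $\ell\in\V_\lambda$. If $q>0$, the radial homotopy on $\N\simeq\bA$ gives $\alpha_v=d\beta_v$, with $\beta_v$ linear in $v$ and holomorphic in all variables. Then $\phi$ is the coboundary of the cochain
\[ \psi(\xi_1\wedge\cdots\wedge\xi_{q-1}\otimes v)(\gamma)=\beta_{\gamma v}(\gamma)(\gamma\xi_1,\dots,\gamma\xi_{q-1}). \]
The theorem now follows from Lemma \ref{lem:Tempered}.
\end{proof}

\section{Application to Hamiltonian loop group spaces}\label{sec:Application}
In this section we identify the groups in Theorem \ref{thm:Ext} with sheaf cohomology, and deduce the Borel-Weil-Bott and Riemann-Roch theorems. The relation between the Cousin complex and the BGG resolution goes back to Kempf \cite{Kempf}; for loop groups see \cite[Chapter 14]{PS} and \cite[Chapter 9]{Kumar}. We need it for the full spaces of local cohomology, and not only for their finite energy vectors.

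\subsection{The Cousin complex.}
By (B2) and Proposition \ref{prop:Acyclic}, the cohomology of $L_\mu|_{U_w}$ with supports in $Y_w$ is computed by the augmented \v{C}ech complex of the sets $\{x_i\ne0\}$, where $x_i$ are the coordinates on $\bC^{l(w)}$. Laurent expansion shows that it is concentrated in degree $l(w)$. In that degree it is the space $\cH_w(\mu)$ of holomorphic functions on $\bA\times(\bC^\times)^{l(w)}$ involving only negative powers of each $x_i$.

By (B1) the sets $X_p=\bigcup_{l(w)\le p}Y_w$ are open, and the $Y_w$ with $l(w)=p$ are closed in $X_p$. It follows that $\rH^q(X_p,L_\mu)$ is independent of $p$ for $p>q$, and so equals $\rH^q(X,L_\mu)$. The spectral sequence of the filtration identifies it with the cohomology of the \emph{Cousin complex}
\begin{equation}\label{eqn:Cousin}
\cO(\N)=\cH_1(\mu)\longrightarrow\bigoplus_{l(w)=1}\cH_w(\mu)\longrightarrow\bigoplus_{l(w)=2}\cH_w(\mu)\longrightarrow\cdots.
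\end{equation}
The components $\delta_{v,w}\colon\cH_v\to\cH_w$ of the differential are connecting homomorphisms. They vanish unless $v<w$, and they commute with morphisms of sheaves.

\begin{proposition}\label{prop:Cousin}
For $\mu=\lambda$ dominant, \eqref{eqn:Cousin} is isomorphic to $\Hom_{\cU}(P_\bullet,\cO(\N))$.
\end{proposition}
\begin{proof}
Let $\mu$ be any weight with $m=\pair{\mu}{\alpha_s^\vee}\ge0$. The operator $D_s=\sR_{f_s}^{m+1}$ is a morphism of sheaves $L_\mu\to L_{s\cdot\mu}$; on each fibre of $X\to L^\omega G/\cP_s$ it is the invariant operator $\cO(m)\to\cO(-m-2)$. Suppose $ws>w$, and use the coordinates in (B3). Elements of $\cH_w(\mu)$ are entire in $t$. Elements of $\cH_{ws}(\mu)$ are Laurent series in $t$, modulo the terms $t^i$ with $i\le m$. Up to sign $\delta_{w,ws}$ is the obvious map, so it is onto, and its kernel consists of the polynomials in $t$ of degree at most $m$. The same is true of $D_s=\partial_t^{m+1}\colon\cH_w(\mu)\to\cH_w(s\cdot\mu)$. Hence there is an isomorphism
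\[ \cH_{ws}(\mu)\simeq\cH_w(s\cdot\mu)\quad\text{taking $\delta_{w,ws}$ to $D_s$.} \]

Choose a reduced expression $w=s_1\cdots s_l$ for each $w$. Let $\delta_w\colon\cH_1(\lambda)\to\cH_w(\lambda)$ be the composition along the chain $1<s_1<s_1s_2<\cdots<w$. Apply the isomorphism above $l$ times, removing reflections from the right and commuting each $D_s$ past the remaining connecting maps. By \eqref{eqn:Singular} the integers $m$ that occur are non-negative. We obtain an isomorphism $\cH_w(\lambda)\simeq\cH_1(w\cdot\lambda)=\cO(\N)$ which takes $\delta_w$ to the surjection $D_{s_1}\cdots D_{s_l}=\sR_{u_w}$. In other words, $\delta_w$ is identified with the restriction map
\[ \Hom_{\cU}(\cU,\cO(\N))\to\Hom_{\cU}(\cU u_w,\cO(\N)). \]

It remains to show $\delta_{v,w}\delta_v=\pm\delta_w$ whenever $w$ covers $v$. Since $\delta_v$ is onto, this identifies $\delta_{v,w}$ with restriction up to sign. We prove by induction on $l(w)$ that the compositions along all maximal chains from $1$ to $w$ agree up to sign. Choose $s$ with $ws<w$, and let $v\ne ws$ be covered by $w$. By the lifting property of the Bruhat order, $vs<v$, and the elements strictly between $vs$ and $w$ are $v$ and $ws$. As \eqref{eqn:Cousin} is a complex, $\delta_{v,w}\delta_{vs,v}=-\delta_{ws,w}\delta_{vs,ws}$. By induction a chain through $v$ may be assumed to pass through $vs$, and it can then be replaced by a chain through $ws$. Chains through $ws$ agree by induction.
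\end{proof}

\subsection{The Borel-Weil-Bott theorem.}
\begin{theorem}\label{thm:BWB}
Let $X=L^\omega H/T$ and let $\mu$ be a weight. If $\mu=w\cdot\lambda$ with $\lambda$ dominant, then $\rH^{l(w)}(X,L_\mu)\simeq\V_\lambda$ as a module for the affine Lie algebra, and $\rH^q(X,L_\mu)=0$ for $q\ne l(w)$. For all other $\mu$, the cohomology vanishes in every degree.
\end{theorem}
\begin{proof}
For $\mu=\lambda$ combine Proposition \ref{prop:Cousin} with Theorem \ref{thm:Ext}. The isomorphism in degree $0$ sends a section to its infinite jet at the base point, viewed as a linear form on the Verma module, so it is equivariant.

For the rest we use Demazure's argument \cite{Dem}. If $\mu$ is not dominant, choose $s$ with $m=\pair{\mu}{\alpha_s^\vee}<0$, and apply Proposition \ref{prop:Fibre} to the $\bP^1$-bundle $\pi\colon X\to L^\omega G/\cP_s$. If $m=-1$ all direct images of $L_\mu$ vanish. If $m<-1$, the only non-zero direct images of $L_\mu$ and $L_{s\cdot\mu}$ are the isomorphic homogeneous bundles $R^1\pi_\ast L_\mu$ and $\pi_\ast L_{s\cdot\mu}$. Then $\rH^q(X,L_\mu)\simeq\rH^{q-1}(X,L_{s\cdot\mu})$. If $\mu=w\cdot\lambda$, repeating this step leads to $\lambda$ after $l(w)$ steps. Otherwise the process either meets $m=-1$ or continues indefinitely, and in both cases all cohomology vanishes.
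\end{proof}

\subsection{Spaces with a compact K\"ahler cross-section.}
Let $\M$ be a proper Hamiltonian $LH$-space with a level $k>0$ prequantum line bundle $L$. Suppose its moment polytope is disjoint from one of the closed facets of the alcove. Let $H'\subset LH$ be the stabilizer of the opposite vertex. This is a compact group, and its complexification is the Levi quotient of a parahoric subgroup $\cP\supset\B$. By the cross-section theorem \cite{MW}, $\M=LH\times_{H'}N$. Here $N$ is a compact Hamiltonian $\wh{H'}$-manifold with the same moment polytope as $\M$, and the same reduced spaces $(\M_\lambda,L_\lambda^{\mathrm{red}})$.

We say $\M$ has a \emph{compact K\"ahler cross-section} if in addition $N$ has an invariant K\"ahler structure. Then $\wh{\cP}$ acts holomorphically on $(N,L|_N)$ through its Levi quotient, and $L$ is a holomorphic line bundle over the complex manifold
\[ \M^\omega=L^\omega H\times_{H'}N=L^\omega G\times_{\cP}N. \]
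Signs are fixed by requiring that the orbit through a regular dominant weight $\lambda$ gives $(X,L_\lambda)$.

\begin{example}
Every integral affine coadjoint orbit is of this type. Any smooth projective $G$-variety with an ample equivariant line bundle occurs as $N$, with $H'=H$, for all sufficiently large $k$.
\end{example}

\begin{theorem}\label{thm:RR}
If $\M$ has a compact K\"ahler cross-section, then for each $q$
\[ \rH^q(\M^\omega,L)\simeq\bigoplus_\lambda\rH^q(\M_\lambda,L^{\mathrm{red}}_\lambda)\otimes\V_\lambda, \]
where $\lambda$ runs over the finitely many dominant weights of level $k$. With $\V_\lambda$ counted as the class of $V_\lambda$ in the fusion ring,
\[ \sum_q(-1)^q\,[\rH^q(\M^\omega,L)]=Q(\M,L). \]
\end{theorem}
\begin{proof}
Let $W_\lambda$ be the irreducible $\wh{H'}$-module with highest weight $\lambda$. By Teleman's theorem \cite{TelQR}, the multiplicity space of $W_\lambda^\ast$ in $\rH^q(N,L)$ is $\rH^q(\M_\lambda,L_\lambda^{\mathrm{red}})$. It vanishes unless $\lambda$ is in the moment polytope, and then $\lambda$ is dominant for the loop group.

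Let $\pi\colon\M^\omega\to L^\omega G/\cP$ be the projection. By Proposition \ref{prop:Fibre}, $R^q\pi_\ast L$ is the homogeneous bundle with fibre $\rH^q(N,L)$. By the same proposition and the finite dimensional Borel-Weil-Bott theorem, the homogeneous bundle with fibre $W_\lambda^\ast$ is the only non-zero direct image of $L_\lambda$ under $X\to L^\omega G/\cP$. By Theorem \ref{thm:BWB} its cohomology is $\V_\lambda$, in degree $0$. So the Leray spectral sequence of $\pi$ degenerates, which proves the first formula.

The multiplicity of $\V_\lambda$ in the alternating sum is that of $W_\lambda^\ast$ in the Euler characteristic of $(N,L)$, namely the Riemann-Roch number of $\M_\lambda$ \cite{MS}. By the $[Q,R]=0$ theorem for loop group spaces \cite{AMW,Mein} and the comparison in \cite{Loi}, this number is also the multiplicity of $V_\lambda$ in $Q(\M,L)$.
\end{proof}

\section{Smooth and Sobolev loops}\label{sec:Smooth}
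In this section $\frac12<r\le\infty$. We show that Theorems \ref{thm:BWB} and \ref{thm:RR} are false for $L^rG$. The argument is independent of Sections \ref{sec:Vanishing} and \ref{sec:Application}.

\subsection{Moduli spaces of framed bundles.}
Let $\Sigma$ be a compact connected Riemann surface with one boundary circle, and let $z$ be a holomorphic coordinate identifying a collar with $1\le|z|\le R_0$. Choose finitely many marked points outside the collar, and a standard parahoric subgroup at each. Let $\Gamma^r\subset L^rG$ consist of the boundary values of maps $\Sigma\to G$ that are holomorphic away from the marked points, and whose germs at those points lie in the chosen subgroups. The complex manifold
\[ \M^r=L^rG/\Gamma^r \]
is the moduli space of parahoric bundles on $\Sigma$ framed along the boundary, cf. \cite[Section 8.11]{PS}. These are the holomorphic models of the moduli spaces of flat connections \cite{Don,MW}. A disc with one marked point gives the affine coadjoint orbits, and a disc with none gives $\Omega H$.

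The projection $L^rG\to\M^r$ has local holomorphic sections. We need two further properties.
\begin{enumerate}
\item[(M1)] There is an effective divisor $\Delta$, supported at the marked points, such that elements of $\Gamma^r$ have poles bounded by $\Delta$, and every holomorphic map congruent to $1$ modulo $\Delta$ is in $\Gamma^r$.
\item[(M2)] For $r<\infty$ and $g\in L^rG$, the subspace $\Lie\N^r_1+\Ad_g\Lie\Gamma^r$ is closed and has finite codimension.
\end{enumerate}
The quotient in (M2) is $\rH^1$ of a vector bundle on the closed surface obtained by capping off $\Sigma$. By (M1) and the maximum principle, an element of $\Gamma^r$ is bounded on the collar in terms of its supremum on the circle.

\begin{theorem}\label{thm:Smooth}
Let $\frac12<r\le\infty$.
\begin{enumerate}
\item[(a)] If a holomorphic line bundle $L$ on $\M^r$ has a non-zero holomorphic section, then $\rH^1(\M^r,L)$ and the Dolbeault group $\rH^{0,1}(\M^r,L)$ have uncountable dimension.
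\item[(b)] The group of topologically trivial holomorphic line bundles on $\M^r$ contains a complex vector space of uncountable dimension.
\end{enumerate}
\end{theorem}
Part (a) applies to the trivial bundle, and to the prequantum line bundle of every integral coadjoint orbit. For the proof put $s=r$ if $r<\infty$, and $s=1$ if $r=\infty$. Fix $\epsilon$ with $0<2\epsilon<s-\frac12$.

\subsection{Almost invariant polynomials.}
For a matrix power series $\gamma=\sum\gamma_iz^i$ let $S_n\gamma=\sum_{i<n}\gamma_iz^i$. If $\gamma_0=1$ put $\Theta_n\gamma=\gamma\,(S_n\gamma)^{-1}$, which is $1+O(z^n)$. For $d\ge1$ define
\[ m=2^{d^2},\qquad n_d=2^dm,\qquad\Psi_d=\Theta_{2^dm}\circ\cdots\circ\Theta_{2m}\circ\Theta_m. \]
Each coefficient of $\Psi_d\gamma$ is a polynomial in finitely many coefficients of $\gamma$. The factors removed in successive steps are like the digits of a number. Multiplying $\gamma$ on the right by a real-analytic loop changes the lowest digit, and reaches the highest one only through a sequence of carries, each of which is small.

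\begin{definition}
A set of pairs $(\gamma,\tilde\gamma)\in\N^s_1\times\N^s_1$ is \emph{controlled} if $\gamma,\tilde\gamma$ are uniformly bounded in the Sobolev norm, and the loops $\gamma^{-1}\tilde\gamma$ extend to uniformly bounded holomorphic maps on a common disc of radius greater than $1$.
\end{definition}

\begin{proposition}\label{prop:Carry}
On a controlled set, for all sufficiently large $d$, the coefficients of $\Psi_d\gamma-1$ and $\Psi_d\tilde\gamma-1$ have norm at most $1$, and those of $\Psi_d\tilde\gamma-\Psi_d\gamma$ have norm at most $n_d^{-\epsilon d/4}$.
\end{proposition}
\begin{proof}
We use the Banach algebra norms $\|\gamma\|_R=\sum|\gamma_i|R^i$, with radii $R_j=m^{\epsilon/(2^jm)}$. Put $\gamma^{(0)}=\gamma$ and $\gamma^{(j+1)}=\Theta_{2^jm}\gamma^{(j)}$, and at step $j$ write $S$ for $S_{2^jm}$. Constants do not depend on $d$ or $j$. We first claim
\begin{equation}\label{eqn:Digits}
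\|(S\gamma^{(j)})^{\pm1}\|_{R_j}\le C,\qquad\|\gamma^{(j+1)}-1\|_1\le2^jCm^{-2\epsilon},\qquad0\le j\le d.
\end{equation}
By the choice of $\epsilon$, the sum $\sum|\gamma_i|(1+i)^{2\epsilon}$ is bounded, and so is the corresponding sum for $\gamma^{-1}$. Concavity of the logarithm gives $R_0^i\le(1+i)^\epsilon$ for $i<m$. Hence $\|S\gamma\|_{R_0}$ and $\|S(\gamma^{-1})\|_{R_0}$ are bounded. Moreover $S\gamma\cdot S(\gamma^{-1})-1$ is the sum of the terms $\gamma_i(\gamma^{-1})_{i'}z^{i+i'}$ with $i,i'<m\le i+i'$. For these $(1+i)(1+i')\ge m$, so the sum has $R_0$-norm at most $Cm^{-\epsilon}$. This bounds $(S\gamma)^{-1}$. The identity
\[ \gamma^{(j+1)}-1=(\gamma^{(j)}-S\gamma^{(j)})(S\gamma^{(j)})^{-1} \]
then completes the case $j=0$. For $1\le j\le d$, induction gives
\[ \|S\gamma^{(j)}-1\|_{R_j}\le m^\epsilon\|\gamma^{(j)}-1\|_1\le2^dCm^{-\epsilon}\le\tfrac12. \]
So $(S\gamma^{(j)})^{\pm1}$ has $R_j$-norm at most $2$, and the same identity proves \eqref{eqn:Digits}. The claim holds equally for $\tilde\gamma$.

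Now let $g_j=(\gamma^{(j)})^{-1}\tilde\gamma^{(j)}$. Then $g_{j+1}=S\gamma^{(j)}\cdot g_j\cdot(S\tilde\gamma^{(j)})^{-1}$ and $S\tilde\gamma^{(j)}=S(S\gamma^{(j)}\cdot g_j)$. Therefore
\[ g_{j+1}-1=\Big[(1-S)\big(S\gamma^{(j)}\cdot(g_j-1)\big)\Big](S\tilde\gamma^{(j)})^{-1}. \]
This series vanishes to order $2^jm$, and $(R_{j+1}/R_j)^{2^jm}=m^{-\epsilon/2}$. By \eqref{eqn:Digits},
\[ \|g_{j+1}-1\|_{R_{j+1}}\le m^{-\epsilon/2}\|g_{j+1}-1\|_{R_j}\le Cm^{-\epsilon/2}\|g_j-1\|_{R_j}. \]
The first radius tends to $1$ as $d\to\infty$, so the corresponding norm of $g_0-1$ is bounded on a controlled set. Thus $\Psi_d\tilde\gamma-\Psi_d\gamma=\gamma^{(d+1)}(g_{d+1}-1)$ has $1$-norm at most $C(Cm^{-\epsilon/2})^{d+1}$, which is less than $n_d^{-\epsilon d/4}$ for large $d$.
\end{proof}

Fix a root homomorphism $SL_2\to G$, and let $e\in\g$ be the image of the upper triangular generator. Choose a linear form $\ell$ on matrices with $\ell(e)=1$. Let $F_d(\gamma)$ be the value of $\ell$ on the coefficient of $z^{n_d}$ in $\Psi_d\gamma$. The differential of $\Theta_n$ at $1$ is $1-S_n$, so
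\begin{equation}\label{eqn:Linear}
F_d(\exp(t\xi))=t\,\ell(\xi_{n_d})+O(t^2),\qquad\xi=\textstyle\sum_i\xi_iz^i\in\Lie\N^s_1.
\end{equation}
Given an integer $k\ge0$ and a sequence $a_d=O(n_d^{\sqrt d})$, define
\[ \co(\gamma,\tilde\gamma)=\sum_{d\ge1}a_d\big(F_d(\tilde\gamma)^{k+1}-F_d(\gamma)^{k+1}\big). \]
By Proposition \ref{prop:Carry}, on each controlled set this series converges uniformly and its sum is bounded. It satisfies $\co(\gamma,\gamma'')=\co(\gamma,\gamma')+\co(\gamma',\gamma'')$.

\subsection{Cocycles on $\M^r$.}
\begin{lemma}\label{lem:Charts}
There is an open cover $\{U_i\}$ of $\M^s$, with holomorphic maps $\gamma_i\colon U_i\to\N^s_1$ and $y_i\colon U_i\to\mathrm{Hol}(\bC^\times,G)$, such that $x=\gamma_i(x)y_i(x)\Gamma^s$ for all $x\in U_i$.
\end{lemma}
\begin{proof}
Let $x_0=g\Gamma^s$. By (M2) there is a finite dimensional space $Z$ of $\g$-valued Laurent polynomials such that the map $\N^s_1\times Z\to\M^s$, $(\gamma,\xi)\mapsto\gamma e^\xi p\,\Gamma^s$, is a submersion at $(1,0)$ when $p=g$. The implicit function theorem solves $\gamma e^\xi p\,\Gamma^s=x$ holomorphically for $(p,x)$ near $(g,x_0)$. Since $L^sG$ is connected, products of exponentials of Laurent polynomials are dense in it. Fix such a $p$ close to $g$, and take $y=e^\xi p$.
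\end{proof}

Suppose $x\in U_i$ is also written as $\gamma y\,\Gamma^s$, with $\gamma\in\N^s_1$, and with $y$ holomorphic on some collar $1\le|z|\le R$ inside the given one. Then
\begin{equation}\label{eqn:Compare}
\gamma^{-1}\gamma_i(x)=y\,\beta\,y_i(x)^{-1}\qquad\text{for some }\beta\in\Gamma^s.
\end{equation}
The left side is holomorphic inside the circle and the right side is holomorphic just outside it. So this loop extends to the disc of radius $R$. Equation \eqref{eqn:Compare} bounds $\beta$ on the circle, and hence on the collar. Consequently the pairs $(\gamma,\gamma_i(x))$ form a controlled set whenever $\gamma,\gamma_i(x)$ are bounded in the Sobolev norm and $y,y_i(x)$ are bounded on a fixed collar.

Taking $(\gamma,y)=(\gamma_j(x),y_j(x))$, we see that $\co_{ij}=\co(\gamma_i,\gamma_j)$ is a holomorphic \v{C}ech $1$-cocycle on $\M^s$. It depends linearly on the sequence $(a_d)$. We restrict it to $\M^r$.

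\subsection{Rational curves.}
We will test these cocycles on the curves given by Hecke modifications close to the boundary. Fix $R>1$ such that $1\le|z|\le R$ is strictly smaller than the given collar, and let $1<|\zeta|<R$. By Weierstrass interpolation on an open Riemann surface containing $\Sigma$, there is a holomorphic function $u$ whose only zero is $\zeta$, with $u'(\zeta)=1$ and $u\equiv1$ modulo $\Delta$. In $SL_2$ we have
\[ \begin{pmatrix}1/u&0\\(1-u)/t&u\end{pmatrix}=\begin{pmatrix}1&t(1/u-1)\\0&1\end{pmatrix}\begin{pmatrix}2-u&t(u-1)\\(1-u)/t&u\end{pmatrix}. \]
By (M1) the last factor maps into $\Gamma^r$. Hence $t\mapsto\exp(t(1/u-1)e)\Gamma^r$ extends to a holomorphic map $x_\zeta\colon\bP^1\to\M^r$, and $x_\zeta(0)$ is the base point $o=\Gamma^r$. Locally $u$ can be chosen continuously in $\zeta$, so these maps are homotopic.

Again by (M1), we may replace $1/u-1$ by any meromorphic function $\phi_\zeta$ that vanishes on $\Delta$ and has the same principal part at $\zeta$, and no other pole. We choose it so that near the boundary
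\begin{equation}\label{eqn:Cauchy}
\phi_\zeta=\frac{z}{\zeta(z-\zeta)}+\psi_\zeta,
\end{equation}
with $\psi_\zeta$ holomorphic on a fixed neighbourhood of $1\le|z|\le R$ and bounded there uniformly in $\zeta$. To do so, multiply the first term by a cut-off function supported in the collar and equal to $1$ near this annulus. The $\bar\partial$-derivative of the product is smooth, with bounds uniform in $\zeta$. Then subtract a uniformly bounded solution of the corresponding $\bar\partial$-equation which vanishes on $\Delta$.

\subsection{Proof of Theorem \ref{thm:Smooth}.}
Let $\sigma$ be a non-zero section of $L$. After translating by an element of $L^rG$ we may assume $\sigma(o)\ne0$. In the definition of $\co$, take $k$ to be the degree of $x_\zeta^\ast L$. This is non-negative and independent of $\zeta$.

\begin{lemma}\label{lem:Nontrivial}
If the class of $(\co_{ij}\sigma)$ in $\rH^1(\M^r,L)$ is zero, then $a_d=O(n_d^C)$ for some $C$.
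\end{lemma}
\begin{proof}
Write $\co_{ij}\sigma=b_j-b_i$. Each point of the curve $x_\zeta$ is represented by a loop holomorphic on $1\le|z|<|\zeta|$. By \eqref{eqn:Compare} with $\gamma=1$, the functions $\co(1,\gamma_i)$ are defined and holomorphic along the curve. The sections $b_i-\co(1,\gamma_i)\sigma$ therefore patch to a section of $x_\zeta^\ast L\simeq\cO(k)$. If $o\in U_0$, it follows that near $t=0$
\begin{equation}\label{eqn:Rational}
\big(b_0/\sigma-\co(1,\gamma_0)\big)(x_\zeta(t))=p_1(t)/p_2(t).
\end{equation}
Here $p_1,p_2$ are polynomials of degree at most $k$, and $p_2$ represents $x_\zeta^\ast\sigma$, normalized by $p_2(0)=1$.

Choose a neighbourhood of $o$ in $\M^r$ on which $\sigma\ne0$ and on which $b_0/\sigma$, $\gamma_0$, $y_0$ are bounded. Every Sobolev norm of $\phi_\zeta$ is bounded by a power of $(|\zeta|-1)^{-1}$. So for suitable constants, $x_\zeta(t)=\exp(t\phi_\zeta e)\Gamma^r$ lies in this neighbourhood whenever $|t|\le\delta=c(|\zeta|-1)^C$. We may also arrange that in this range the loops
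\[ \gamma_{\zeta,t}=\exp\Big(\frac{tz}{\zeta(z-\zeta)}\,e\Big)=\exp\Big(-t\sum_{n\ge1}\zeta^{-n-1}z^ne\Big) \]
are bounded in $\N_1^s$. By \eqref{eqn:Cauchy}, and \eqref{eqn:Compare} with $y=\exp(t\psi_\zeta e)$, the pairs $(\gamma_{\zeta,t},\gamma_0(x_\zeta(t)))$ for all $\zeta$ and $|t|\le\delta$ form a single controlled set. By additivity of $\co$, equation \eqref{eqn:Rational} becomes
\begin{equation}\label{eqn:Coefficient}
p_1(t)=p_2(t)\vartheta(t)-p_2(t)\,\co(1,\gamma_{\zeta,t}),
\end{equation}
with $\vartheta$ holomorphic on $|t|\le\delta$ and bounded there uniformly in $\zeta$. As $p_2$ has no zeros in this disc, $|p_2|\le2^k$ on it. By \eqref{eqn:Linear},
\[ \co(1,\gamma_{\zeta,t})=(-t)^{k+1}\sum_da_d\,\zeta^{-(k+1)(n_d+1)}+O(t^{k+2}). \]
The coefficient of $t^{k+1}$ in $p_1$ is zero. So \eqref{eqn:Coefficient} and the Cauchy inequality for $p_2\vartheta$ give
\[ \Big|\sum_da_d\,\zeta^{-(k+1)(n_d+1)}\Big|\le C\delta^{-k-1}\le C(|\zeta|-1)^{-C}. \]
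The Cauchy inequality on the circle $|\zeta|=1+1/n_d$ now gives $a_d=O(n_d^C)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem} \ref{thm:Smooth}.]
The sequences $a_d=n_d^{\theta\sqrt d}$, $0<\theta\le1$, are linearly independent modulo sequences of polynomial growth in $n_d$. By Lemma \ref{lem:Nontrivial} they give linearly independent classes in $\rH^1(\M^r,L)$. Using a smooth partition of unity on the Hilbert manifold $\M^s$, write $\co_{ij}=\chi_j-\chi_i$ with $\chi_i$ smooth. The forms $\bar\partial\chi_i\otimes\sigma$ patch to a $\bar\partial$-closed form on $\M^r$. If it equals $\bar\partial\chi$, then $b_i=\chi_i\sigma-\chi$ trivializes the cocycle. This proves (a).

For (b) take $L$ trivial, $\sigma=1$ and $k=0$. The transition functions $\exp(2\pi\mathrm i\,\co_{ij})$ define a topologically trivial line bundle. If it is holomorphically trivial, then on a finer cover $\co_{ij}-b_j+b_i$ is integer-valued for some holomorphic $b_i$. The differentials of the functions $b_i-\co(1,\gamma_i)$ then patch to a holomorphic $1$-form on each curve $x_\zeta$, and this form must vanish. So the left side of \eqref{eqn:Rational} is constant, and the proof of Lemma \ref{lem:Nontrivial} again gives $a_d=O(n_d^C)$.
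\end{proof}

\subsection{Remarks on other models.}\label{sec:Remarks}
Each partial sum of the series for $\co_{ij}$ is a coboundary, and the full sum is the coboundary of $\co(1,\gamma_i)$ on the dense subset of real-analytic framings. This explains why the classes in Theorem \ref{thm:Smooth} are not seen on Schubert varieties, or in the algebraic models of \cite{Kumar,Mathieu,TelBWB}. It also shows that the coboundaries are not closed under locally uniform convergence. Passing from finite energy vectors to actual sheaf cohomology, as we did in Section \ref{sec:Vanishing}, is therefore not a formality.

Theorem \ref{thm:Smooth} holds in every genus, whereas Theorem \ref{thm:RR} does not cover the moduli spaces whose moment polytope meets every facet of the alcove. In view of \cite{TelBWB} we expect that for these spaces too the real-analytic cohomology of the prequantum line bundle is concentrated in degree $0$ and equals $Q(\M,L)$. We have not proved this. Our argument uses the fact that $\N$ has only countably many orbits on $X$, and this fails in positive genus.

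\appendix
\section{Sheaf cohomology on the model space.}
The space $\bA$ is the union of the compact polydiscs
\[ \mathbb D_j=\{(a_n):|a_n|\le j(1+1/j)^{-n}\}. \]
Each has the product topology, and a subset of $\bA$ is open if and only if it meets every $\mathbb D_j$ in a relatively open set. For related results on the $\bar\partial$-equation in such spaces see \cite{CP}. We use Bungart's theorem \cite{Bungart}: on a finite dimensional Stein manifold, the sheaf of holomorphic functions with values in a Banach space has no higher cohomology. We write $\cO_b(B)$ for the Banach space of bounded holomorphic functions on an open set $B$.

\begin{proposition}\label{prop:Acyclic}
If $Z=\bC^a\times(\bC^\times)^b$, then $\rH^q(\bA\times Z,\cO)=0$ for $q>0$.
\end{proposition}
\begin{proof}
Exhaust $Z$ by compact products $Z_j$ of discs and annuli. The sets $K_j=\mathbb D_j\times Z_j$ determine the topology of $\bA\times Z$. So the global sections of any sheaf are the inverse limit of its sections over the $K_j$. A flabby resolution of $\cO$ restricts to a soft resolution on each $K_j$, with surjective restriction maps. By the Milnor exact sequence it suffices to show that $\rH^q(K_j,\cO)=0$ for $q>0$, and that $\varprojlim^1\cO(K_j)=0$. Here $\cO(K_j)$ is the space of germs near $K_j$.

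A class in $\rH^q(K_j,\cO)$ is represented by a \v{C}ech cocycle on finitely many open sets covering $K_j$. After shrinking them, its components are bounded. Choose an absolutely convex open neighbourhood $B$ of $0$ such that each $x+2B$, $x\in K_j$, lies in one of these sets. Split $\bA=\bC^n\times\bA''$ and $K_j=K'\times\mathbb D''$, where $K'\subset\bC^n\times Z$. For large $n$ we have $\mathbb D''\subset B''=B\cap\bA''$. The cover is then refined by the sets $W_x\times B''$, where $x\in K'$ and $W_x=(x+B)\cap(\bC^n\times Z)$. Our cocycle becomes a holomorphic cocycle on $\{W_x\}$ with values in $\cO_b(B'')$. By Bungart's theorem its class vanishes on a Stein neighbourhood of $K'$.

Next let $f_j\in\cO(K_j)$. The function $f_j$ is bounded on the product of a balanced neighbourhood of $\mathbb D_j$ and a neighbourhood of $Z_j$. Truncating its Taylor series in $\bA$ and its Laurent series in $Z$ gives $p_j\in\cO(\bA\times Z)$ with $|f_j-p_j|\le2^{-j}$ on an open set $W_j\supset K_j$. The set $\bigcap_{i\ge j}W_i$ is open, since on each $K_l$ it is a finite intersection. Hence
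\[ g_j=\sum_{i\ge j}(f_i-p_i)-\sum_{i<j}p_i \]
belongs to $\cO(K_j)$, and $g_j-g_{j+1}=f_j$. Thus $\varprojlim^1\cO(K_j)=0$.
\end{proof}

\begin{proposition}\label{prop:Fibre}
Let $U\subset\bA$ be open, let $N$ be a compact complex manifold with a holomorphic vector bundle $L$, and let $\pi\colon U\times N\to U$ be the projection. Then $R^q\pi_\ast L=\cO_U\otimes\rH^q(N,L)$.
\end{proposition}
\begin{proof}
Since $\pi$ is proper, the stalk at $x$ is the cohomology of the restriction of the sheaf to $\{x\}\times N$. This restriction is the direct limit, over neighbourhoods $B$ of $x$, of the sheaves of holomorphic sections of $L\otimes\cO_b(B)$ on $N$. Cohomology on $N$ commutes with this limit. By Bungart's theorem, the cohomology of each of these sheaves is computed by the \v{C}ech complex of $L$ for a finite trivializing Stein cover, after taking the completed tensor product with $\cO_b(B)$. That \v{C}ech complex consists of nuclear Fr\'echet spaces and has finite dimensional cohomology. So the result is $\rH^q(N,L)\otimes\cO_b(B)$, and the proposition follows on passing to the limit.
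\end{proof}

\begin{thebibliography}{99}
\bibitem{AMW} A. Alekseev, E. Meinrenken, C. Woodward, \emph{The Verlinde formulas as fixed point formulas}, J. Symplectic Geom. 1 (2001).
\bibitem{Bungart} L. Bungart, \emph{Holomorphic functions with values in locally convex spaces and applications to integral formulas}, Trans. Amer. Math. Soc. 111 (1964).
\bibitem{CP} J. F. Colombeau, B. Perrot, \emph{The $\bar\partial$ equation in D.F.N. spaces}, J. Math. Anal. Appl. 78 (1980).
\bibitem{Dem} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. 33 (1976).
\bibitem{Don} S. K. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992).
\bibitem{GL} H. Garland, J. Lepowsky, \emph{Lie algebra homology and the Macdonald-Kac formulas}, Invent. Math. 34 (1976).
\bibitem{GW} R. Goodman, N. Wallach, \emph{Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}, J. Reine Angew. Math. 347 (1984).
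\bibitem{Kempf} G. Kempf, \emph{The Grothendieck-Cousin complex of an induced representation}, Adv. Math. 29 (1978).
\bibitem{Kumar} S. Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Progr. Math. 204, Birkh\"auser, 2002.
\bibitem{LZ} L. Lempert, N. Zhang, \emph{Dolbeault cohomology of a loop space}, Acta Math. 193 (2004).
\bibitem{Loi} Y. Loizides, \emph{Geometric K-homology and the Freed-Hopkins-Teleman theorem}, J. Noncommut. Geom. 16 (2022).
\bibitem{LS} Y. Loizides, Y. Song, \emph{Quantization of Hamiltonian loop group spaces}, Math. Ann. 374 (2019).
\bibitem{Mathieu} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac-Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).
\bibitem{Mein} E. Meinrenken, \emph{Twisted K-homology and group-valued moment maps}, Int. Math. Res. Not. (2012).
\bibitem{MS} E. Meinrenken, R. Sjamaar, \emph{Singular reduction and quantization}, Topology 38 (1999).
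\bibitem{MW} E. Meinrenken, C. Woodward, \emph{Hamiltonian loop group actions and Verlinde factorization}, J. Differential Geom. 50 (1998).
\bibitem{Meyer} R. Meyer, \emph{Combable groups have group cohomology of polynomial growth}, Q. J. Math. 57 (2006).
\bibitem{Neeb} K.-H. Neeb, \emph{Borel-Weil theory for loop groups}, in: Infinite dimensional K\"ahler manifolds, Birkh\"auser, 2001.
\bibitem{PS} A. Pressley, G. Segal, \emph{Loop groups}, Oxford University Press, 1986.
\bibitem{RW} A. Rocha-Caridi, N. Wallach, \emph{Projective modules over graded Lie algebras I}, Math. Z. 180 (1982).
\bibitem{TelBWB} C. Teleman, \emph{Borel-Weil-Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).
\bibitem{TelQR} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\end{thebibliography}
\end{document}
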